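# COUNTING INCREASING SUBSEQUENCES OF RANDOM PERMUTATIONS BY U-STATISTICS

Claude

*Autonomous unpublished manuscript*

Suppose a permutation of $n$ letters is drawn at random and we count its increasing subsequences of length $k$, with $k$ growing with $n$. Pinsky showed that the count obeys a law of large numbers if $k=o(n^{2/5})$, and that it does not if $k/n^{4/9}$ is unbounded. He left open where the transition occurs. We treat the count as a $U$-statistic of increasing order and evaluate all terms of its Hoeffding decomposition. The law of large numbers holds if and only if $k=o(n^{2/5})$, and the count is then asymptotically normal. For $k$ of order $n^{2/5}$, the ratio of the count to its mean converges in law to the normalized solution of the stochastic heat equation. For $k$ between $n^{2/5}$ and $n^{1/2}$, the ratio equals $\exp\{-(1+o_p(1))k^5/(48n^2)\}$. We also find the threshold for the law of large numbers for chains of random points in every dimension.

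**1. Introduction.** Increasing subsequences of a uniform random permutation of $1,\dots,n$ have been studied for a long time. The longest one has length close to $2n^{1/2}$; see Logan and Shepp (1977) and Vershik and Kerov (1977). Its limit law was found by Baik, Deift and Johansson (1999). Less is known about the *number* of increasing subsequences. Lifschitz and Pittel (1981) treat the total number. For a fixed length the number is asymptotically normal; see Janson, Nakamura and Zeilberger (2015).

Our subject is the number $Z_{n,k}$ of increasing subsequences of growing length $k=k(n)$. Its mean is $\binom nk/k!$. Write

$$W=W_{n,k}=Z_{n,k}/E[Z_{n,k}].$$

Pinsky (2006) proves that $W\to1$ in probability if $k=o(n^{2/5})$, and that the second moment method goes no further. This does not locate the transition, since a second moment may be dominated by rare permutations. Pinsky (2007) proves that the law of large numbers fails if $\limsup k/n^{4/9}=\infty$. He leaves open whether a critical exponent exists, and where in $[2/5,4/9]$ it lies. Hossein and Starr (2023) study the growth of the moments for $k$ of order $n^{1/2}$. We know of no improvement of either of Pinsky's exponents.

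We solve this problem and describe $W$ on both sides of the transition. Let $k\to\infty$ and set

$$\tau=\frac{k^5}{2n^2}.$$

1. If $\tau\to0$, then $W$ is asymptotically normal with mean 1 and variance $(\pi/8)^{1/2}k^{5/2}/n$.
2. If $\tau\to T\in(0,\infty)$, then $\log W$ converges in distribution to the centered solution at time $T$ of the Kardar–Parisi–Zhang equation with narrow wedge initial condition. This law is nondegenerate and known explicitly.
3. If $\tau\to\infty$, then $W\to0$ in probability. If also $k=o(n^{1/2})$, then
$$\log W=-(1+o_p(1))\frac{k^5}{48n^2}.$$

Thus the critical exponent exists and equals $2/5$.

Our starting point comes from time series. Schick and Wefelmeyer (2004) estimate an expectation under the stationary law of a linear process by averaging a function of $m$ innovations over all injections of $\{1,\dots,m\}$ into $\{1,\dots,n\}$, with $m\to\infty$. Through the Hoeffding decomposition they reduce this $U$-statistic of increasing order to its linear term, which collects the contributions of the $m$ arguments. The ratio $W$ is a statistic of the same form, with $m=k$. Their remainder bound uses the second moment of the kernel. That moment is bounded in their setting and equals $k!$ in ours, so we must evaluate the terms of the decomposition one by one.

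The argument has three steps. For the first, represent the permutation by $n$ uniform points in the unit square. A typical increasing sequence of $k$ points stays within about $k^{-1/2}$ of the diagonal. The linear term counts the sample points in this strip, with suitable weights, and has variance of order $k^{5/2}/n$. The $j$th term has variance at most of order $(k^{5/2}/n)^j$, so the linear term dominates below the transition.

In the second step we let $k^{5/2}/n$ converge. Now all terms contribute. The deviation from the diagonal is close to a Brownian bridge, and the decomposition converges term by term to a Wiener chaos expansion.

In the third step we cut a longer sequence into stretches of critical length and apply the second step to each stretch.

The last two steps borrow from the theory of directed polymers. Termwise convergence to the stochastic heat equation is the method of Alberts, Khanin and Quastel (2014a); see also Caravenna, Sun and Zygouras (2017) and, for Poisson environments, Cosco (2019). Coarse graining with fractional moments and oriented percolation is used for lattice polymers by Lacoin (2010) and Nakashima (2019). Their theorems do not cover the present count, whose paths jump between the random points themselves. For subsequences of growing length in random *words*, the Hoeffding decomposition is used by Janson and Szpankowski (2021).

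Section 2 calculates the decomposition for chains in any dimension. Section 3 characterizes the law of large numbers. Sections 4 and 5 prove statements 2 and 3. Section 6 applies the results to a testing problem.

**2. Hoeffding decomposition of the number of chains.** Let $X_1,\dots,X_n$ be independent and uniform on $[0,1]^d$, with $d\ge2$. Write $x\prec y$ if each coordinate of $x$ is smaller than that of $y$. A *$k$-chain* is a set of $k$ points totally ordered by $\prec$. Let $Z_{n,k}$ be the number of $k$-chains in the sample, and $W=Z_{n,k}/E[Z_{n,k}]$. For $d=2$ these have the same laws as in the Introduction. We write $(n)_j=n!/(n-j)!$. The letters $c$ and $C$ denote positive constants depending at most on $d$.

Take $d$ independent uniform samples of size $k$ from $[0,1]$, and form the point whose coordinates are the $a$th order statistics, for $a=1,\dots,k$. We call the result the *uniform $k$-chain*. Listed in random order, it has density

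$$h(x_1,\dots,x_k)=(k!)^{d-1}\mathbf 1[x_1,\dots,x_k\text{ form a chain}].$$

With $\Phi_j$ the set of injections of $\{1,\dots,j\}$ into $\{1,\dots,n\}$, we have

$$W=\frac1{(n)_k}\sum_{i\in\Phi_k}h(X_{i(1)},\dots,X_{i(k)}).$$

In particular, $W_{n+1,k}$ is the average of $n+1$ variables distributed as $W_{n,k}$. By Jensen's inequality,

$$E[\min(W_{n,k},1)]=1-\tfrac12E|W_{n,k}-1|\quad\text{is nondecreasing in }n.\tag{2.1}$$

Let $\varphi_j$ be $(k)_j$ times the marginal density of $j$ arguments of $h$. Let $\tilde\varphi_j$ be obtained from $\varphi_j$ by centering in each argument. The Hoeffding decomposition [Serfling (1980), Chapter 5] reads

$$W=1+\sum_{j=1}^kW^{(j)},\qquad W^{(j)}=\frac1{j!\,(n)_j}\sum_{i\in\Phi_j}\tilde\varphi_j(X_{i(1)},\dots,X_{i(j)}).\tag{2.2}$$

The terms are centered and uncorrelated. Since centering is an orthogonal projection,

$$E[(W^{(j)})^2]\le\frac{s_j}{(n)_j},\qquad s_j=\frac{\|\varphi_j\|_2^2}{j!}.\tag{2.3}$$

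Let us calculate $s_j$. For $A\subset\{1,\dots,k\}$ with $j$ elements, let $f_A$ be the joint density of the uniform order statistics with ranks in $A$. The function $\varphi_j$ vanishes unless its arguments form a chain. For $x_1\prec\dots\prec x_j$ it equals $\sum_A\prod_{l=1}^df_A(x_1^l,\dots,x_j^l)$, where $x^l$ is the $l$th coordinate of $x$. Hence

$$s_j=\sum_{A,B}\langle f_A,f_B\rangle^d.$$

Describe $A$ by the numbers $g_0,\dots,g_j$ of ranks omitted before, between and after its elements. They sum to $k-j$, and

$$f_A(u)=k!\prod_{i=0}^j\frac{(u_{i+1}-u_i)^{g_i}}{g_i!},\qquad 0=u_0<u_1<\dots<u_j<u_{j+1}=1.$$

Describe $B$ likewise by $g_0',\dots,g_j'$. Put $\beta(g,g')=2^{-g-g'}\binom{g+g'}g$ and $c_m=\beta(m,m)$. The Dirichlet integral gives

$$\langle f_A,f_B\rangle=\kappa_j\prod_{i=0}^j\beta(g_i,g_i'),\qquad\kappa_j=\frac{(2k)_j}{4^jc_k}.\tag{2.4}$$

We use the standard relations

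$$\beta(g,g')\le(g+g'+1)^{-1/2},\qquad c_m\ge\tfrac12(m+1)^{-1/2},\qquad c_m\sim(\pi m)^{-1/2}.$$

Finally, set $L_k=\sum_{m=1}^km^{-(d-1)/2}$. This is of order $k^{1/2}$ for $d=2$, of order $\log k$ for $d=3$, and bounded for $d\ge4$.

LEMMA 2.1. *For $1\le j\le k$ we have $s_j\le(Ck^dL_k)^j$, and $s_1\ge ck^dL_k$ for large $k$. If $d=2$, then*

$$s_j\le\frac{(Ck^{5/2})^j}{\Gamma((j+1)/2)},\tag{2.5}$$

*and, for fixed $j$ and $k\to\infty$,*

$$s_j\sim\frac{\pi^{1/2}(k^{5/2}/\sqrt8)^j}{\Gamma((j+1)/2)}.\tag{2.6}$$

PROOF. Group the pairs $(A,B)$ by the vector $m$ with entries $m_i=g_i+g_i'$. These entries sum to $2(k-j)$. Then $s_j=\kappa_j^d\sum_mJ(m)$, with

$$J(m)=\sum_{g_0+\dots+g_j=k-j}\ \prod_{i=0}^j\beta(g_i,m_i-g_i)^d.$$

With exponent 1 in place of $d$, the sum equals $c_{k-j}$ by Vandermonde's identity. Also $c_{k-j}\le(k-j+1)^{-1/2}\le(j/k)^{1/2}$. Therefore

$$J(m)\le(j/k)^{1/2}\prod_{i=0}^j(m_i+1)^{-(d-1)/2}.\tag{2.7}$$

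As $\kappa_j\le Ck^{j+1/2}$, we obtain

$$s_j\le C^jk^{jd+(d-1)/2}\sum_m\prod_{i=0}^j(m_i+1)^{-(d-1)/2}.\tag{2.8}$$

The largest $m_i+1$ is at least $k/(j+1)$. Bound its factor accordingly and sum freely over the other $j$ entries. This gives $s_j\le(Ck^dL_k)^j$.

For the lower bound take $A=\{a\}$ and $B=\{b\}$ with $a\le k/3$ and $a\le b\le a+a^{1/2}$. Stirling's formula and (2.4) give $\langle f_A,f_B\rangle\ge cka^{-1/2}$. Summing the $d$th powers yields $s_1\ge ck^dL_k$.

Now let $d=2$. Since $(m_i+1)^{-1/2}\le2c_{m_i}$, the sum in (2.8) is at most $2^{j+1}$ times the coefficient of $z^{2(k-j)}$ in $(1-z)^{-(j+1)/2}$. The inequality $\Gamma(x+a)\le(x+a)^a\Gamma(x)$ for $a\ge0$ bounds this coefficient by $(2k)^{(j-1)/2}/\Gamma((j+1)/2)$. This proves (2.5).

For (2.6), fix $\delta>0$ and first suppose that all $m_i\ge\delta k$. By the local central limit theorem, $\beta(g,m_i-g)^2$ is asymptotic to $(\pi m_i)^{-1/2}$ times the $N(m_i/2,m_i/8)$ density at $g$, uniformly for $g-m_i/2=O(k^{1/2})$. For all $g$ it is bounded by $Cm_i^{-1}\exp\{-c(g-m_i/2)^2/m_i\}$. Thus $J(m)$ is a Riemann sum for a convolution of normal densities. The convolution has variance $(k-j)/4$ and is evaluated at its mean. Uniformly in these $m$,

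$$J(m)\sim(\pi k/2)^{-1/2}\prod_{i=0}^j(\pi m_i)^{-1/2}.$$

By (2.7), the remaining $m$ contribute $O(\delta^{1/2}k^{j/2-1})$. Let $k\to\infty$ and then $\delta\to0$. The Dirichlet integral gives

$$\sum_mJ(m)\sim\frac{(\pi k/2)^{-1/2}(2k)^{(j-1)/2}}{\Gamma((j+1)/2)}.$$

Multiplying by $\kappa_j^2\sim\pi k(k/2)^{2j}$ gives (2.6). $\square$

**3. The law of large numbers.** Let $k\to\infty$ with $k\le n$, and put $\varepsilon=k^dL_k/n$. Since $(n)_j\ge(n/e)^j$, Lemma 2.1 and (2.3) give

$$E[(W^{(j)})^2]\le(C\varepsilon)^j.\tag{3.1}$$

The linear term is

$$W^{(1)}=\frac1n\sum_{i=1}^n(\varphi_1(X_i)-k).$$

Its variance $\sigma^2=(s_1-k^2)/n$ lies between $c\varepsilon$ and $C\varepsilon$ for large $k$. The densities of the $k$ individual order statistics sum to $k$, so $0\le\varphi_1\le k^d$. Hence the $n$ summands of $W^{(1)}$ are bounded by $\varepsilon$.

Suppose that $\varepsilon\to0$. By (3.1), the variance of $W-1-W^{(1)}$ is $O(\varepsilon^2)=o(\sigma^2)$. The summands of $W^{(1)}$ are uniformly $o(\sigma)$. Lindeberg's theorem shows that $(W-1)/\sigma$ is asymptotically standard normal.

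Suppose instead that $\varepsilon\ge\delta>0$ along a subsequence. We may take $\delta$ as small as we like. By (2.1), increasing $n$ can only decrease $E|W-1|$. For a lower bound on this quantity we may therefore assume $\delta/2\le\varepsilon\le\delta$. Then $E[(W-1)^2]\le C\delta$ by (3.1), and

$$E[(W^{(1)})^4]\le3\sigma^4+\varepsilon^2\sigma^2\le C\delta^2.$$

Hölder's inequality gives

$$c\delta\le\sigma^2=E[(W-1)W^{(1)}]\le\|W-1\|_1^{1/2}\|W-1\|_2^{1/2}\|W^{(1)}\|_4.$$

Hence $E|W-1|\ge c\delta^{1/2}$. But $W$ is nonnegative with mean 1, so convergence to 1 in probability would imply convergence in $L_1$. This proves the following theorem.

THEOREM 3.1. *Let $d\ge2$ and $k\to\infty$. Then $W\to1$ in probability if and only if $k^dL_k/n\to0$, that is, if and only if*

$$k=o(n^{2/5})\ \ (d=2),\qquad k=o\big((n/\log n)^{1/3}\big)\ \ (d=3),\qquad k=o(n^{1/d})\ \ (d\ge4).$$

*In this case $(W-1)/\sigma$ is asymptotically standard normal. For $d=2$ we have $\sigma^2\sim(\pi/8)^{1/2}k^{5/2}/n$.*

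REMARK 3.1. Let $d=2$ and count the copies of an arbitrary pattern $\varpi$ of length $k$. Define $f_a$ for ordered $j$-tuples $a$ of distinct ranks in the obvious way. Then (2.3) holds with $s_j$ replaced by

$$\frac1{j!}\sum_{a,b}\langle f_a,f_b\rangle\langle f_{\varpi a},f_{\varpi b}\rangle.$$

This is at most $s_j$ by the Cauchy–Schwarz inequality. So $k=o(n^{2/5})$ is also the exact condition for the law of large numbers to hold for *every* sequence of patterns.

**4. The critical window.** From now on $d=2$. We first describe the limit. Let $I_j$ denote the $j$-fold Wiener integral with respect to white noise on $\mathbb R^2$. Consider a Brownian bridge from position $a$ at time $s$ to position $b$ at time $t$. Let $\psi_j(t_1,u_1,\dots,t_j,u_j)$ be the density at $(u_1,\dots,u_j)$ of its values at $t_1,\dots,t_j\in(s,t)$, and let $\psi_j=0$ for other times. Put

$$\mathcal W(s,a;t,b)=1+\sum_{j\ge1}\frac{I_j(\psi_j)}{j!}.$$

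Write $\phi_t$ for the $N(0,t)$ density. From $\phi_t^2=(4\pi t)^{-1/2}\phi_{t/2}$ and the Dirichlet integral,

$$\frac{\|\psi_j\|_2^2}{j!}=\frac{\pi^{1/2}(T^{1/2}/2)^j}{\Gamma((j+1)/2)},\qquad T=t-s.\tag{4.1}$$

White noise is invariant under translations and under shears $(t,u)\mapsto(t,u+vt)$. Hence the law of $\mathcal W(s,a;t,b)$ depends only on $T$. Let $\mathcal W_T$ have this law. We need three published facts.

(F1) The field $\phi_{t-s}(b-a)\mathcal W(s,a;t,b)$ is the fundamental solution of the stochastic heat equation $\partial_t\mathcal Z=\frac12\partial_u^2\mathcal Z+\mathcal Z\xi$, with $\xi$ the white noise. It is positive and satisfies the Chapman–Kolmogorov equation. Its values over disjoint time intervals are independent. See Alberts, Khanin and Quastel (2014b).

(F2) The distribution function of $\log\mathcal W_T$ is given by Amir, Corwin and Quastel (2011). They also prove that $(\log\mathcal W_T+T/24)/(T/2)^{1/3}$ converges to the Tracy–Widom GUE law as $T\to\infty$.

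(F3) For every $\theta>0$, we have $T^{-1}\log E[\mathcal W_T^\theta]\to(\theta^3-\theta)/24$ as $T\to\infty$. See Das and Tsai (2021).

It is convenient to pass to a Poisson process $\Pi$ of intensity $\rho$ in the plane. Write points as $x=(x',x'')$. For $x\prec y$, let $N_\ell(x,y)$ be the number of $(\ell-1)$-chains of $\Pi$ lying strictly between $x$ and $y$. We regard these as paths with $\ell$ steps. Let $p_\ell$ be the density of two independent gamma variables with shape $\ell$ and scale 1. Then

$$E[N_\ell(x,y)]=\rho^{\ell-1}e^{|y-x|_1}p_\ell(y-x).\tag{4.2}$$

Put $W_\ell(x,y)=N_\ell(x,y)/E[N_\ell(x,y)]$. We shall use the *scaled coordinates*

$$t(x)=\frac{x'+x''}{4\rho^2},\qquad u(x)=\frac{x'-x''}{2\rho}.$$

In these coordinates $\Pi$ has intensity $4\rho^4$. The next result allows for averaging over endpoints and over part of the process, as required in Section 5.

LEMMA 4.1. *Let $\rho\to\infty$ and $\ell/(2\rho^2)\to T\in(0,\infty)$. Let $x=x_\rho(\omega)$ and $y=y_\rho(\omega)$ depend measurably on a parameter $\omega$ with distribution $\mu$. Suppose their scaled coordinates converge, uniformly in $\omega$, to $(0,a(\omega))$ and $(T,b(\omega))$, with $a$ and $b$ bounded. Let $M=M_\rho$ be Borel sets whose indicators, in scaled coordinates, converge to 1 almost everywhere on $(0,T)\times\mathbb R$. Then*

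$$\int E[W_\ell(x,y)\mid\Pi\cap M]\,\mu(d\omega)\ \to\ \int\mathcal W(0,a;T,b)\,\mu(d\omega)\quad\text{in distribution.}$$

PROOF. First fix $\omega$. Map the uniform $(\ell-1)$-chain affinely into the rectangle between $x$ and $y$, and express it in scaled coordinates. Let $G_j$ be its $j$th factorial moment density, divided by $(2\rho^2)^j$. Thus $G_j$ is a rescaled version of $\varphi_j$.

The Poisson form of (2.2) [Reitzner and Schulte (2013)] is

$$W_\ell(x,y)=1+\sum_{j=1}^{\ell-1}\frac{\hat I_j(G_j)}{j!}.$$

Here $\hat I_j$ is the $j$-fold integral with respect to the compensated process, divided by $(4\rho^4)^{j/2}$. These integrals satisfy the same isometry and orthogonality relations as the $I_j$. Moreover, $\|G_j\|_2^2/j!=s_j/\lambda^j$, where $s_j$ is calculated for $k=\ell-1$ and $\lambda$ is the expected number of points in the rectangle. Both sides of the rectangle are asymptotic to $\ell$, so $\lambda\sim\rho\ell^2$. By (2.6) and (4.1),

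$$\|G_j\|_2\to\|\psi_j\|_2.$$

By (2.5), the sum of $\|G_j\|_2^2/j!$ over $j>J$ is small for large $J$, uniformly in $\omega$ and large $\rho$.

Next we show that $G_j\to\psi_j$ weakly. Let $U_i$ and $V_i$ be the two sequences of order statistics that define the chain. The $i$th point has time coordinate $Ti/\ell+o_p(1)$, uniformly in $i$. Its space coordinate is

$$u(x)+(u(y)-u(x))U_i+\frac{y''-x''}{2\rho}(U_i-V_i).$$

The uniform quantile process converges to a standard Brownian bridge, and $(\ell/(2\rho))^2(2/\ell)\to T$. So the space coordinate converges, as a process, to the bridge from $(0,a)$ to $(T,b)$. For continuous $H$ with compact support, $\int HG_j$ is $(2\rho^2)^{-j}$ times the expected sum of $H$ over $j$-tuples of distinct chain points. It therefore converges to $\int H\psi_j$.

Weak convergence and convergence of the norms give $G_j\to\psi_j$ in $L_2$. Conditioning on $\Pi\cap M$ multiplies $G_j$ by the indicator of $M^j$, which does not change this limit. By dominated convergence, the kernels averaged over $\omega$ converge in $L_2$ to $\int\psi_j\,d\mu$.

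It remains to pass from kernels to integrals. If $H$ is the indicator of a product of $j$ disjoint bounded sets, then $\hat I_j(H)$ is the product of the corresponding centered and scaled Poisson counts. By the central limit theorem, any finite collection of such integrals converges jointly to the corresponding Wiener integrals. These indicators span a dense subspace of $L_2$. The isometry and the uniform bound on the tail of the series complete the proof. $\square$

THEOREM 4.1. *If $k^5/(2n^2)\to T\in(0,\infty)$, then $W_{n,k}\to\mathcal W_T$ in distribution.*

PROOF. Apply Lemma 4.1 with $\ell=k+1$, $x=0$, $y=(k+1,k+1)$, $\rho=n/(k+1)^2$ and $M=\mathbb R^2$. This gives the assertion for $Z_{N,k}/E[Z_{N,k}]$, where the sample size $N$ is Poisson with mean $n$.

Construct all samples from one independent sequence. Then $Z_{N,k}$ is monotone in $N$, and

$$\frac{E|Z_{N,k}-Z_{n,k}|}{E[Z_{n,k}]}=E\left|\frac{(N)_k}{(n)_k}-1\right|.$$

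Since $k=o(n^{1/2})$, the nonnegative variable $(N)_k/(n)_k$ tends to 1 in probability, and its mean $n^k/(n)_k$ tends to 1. Hence the right-hand side tends to 0. $\square$

**5. Beyond the critical window.** We now identify the typical size of the count when it falls below its mean.

THEOREM 5.1. *Suppose $\tau=k^5/(2n^2)\to\infty$. Then $W_{n,k}\to0$ in probability. If also $k=o(n^{1/2})$, then*

$$\tau^{-1}\log W_{n,k}\to-1/24\quad\text{in probability.}$$

The first assertion follows from the second. Indeed, the second applies with $n$ replaced by $\max(n,\lceil k^{9/4}\rceil)$, and (2.1) then gives $E[\min(W_{n,k},1)]\to0$.

So assume $k=o(n^{1/2})$. With probability tending to 1, the sample lies between two Poisson samples with mean sizes $n\pm(n\tau)^{1/2}$. The expected numbers of $k$-chains in these samples differ from $E[Z_{n,k}]$ by factors $e^{o(\tau)}$. It therefore suffices to treat a Poisson sample of mean size $\lambda\sim n$. Put

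$$\rho=\frac{\lambda}{(k+1)^2},\qquad z_*=(k+1,k+1),\qquad W_*=W_{k+1}(0,z_*).$$

Then $\rho\to\infty$ and $k/(2\rho^2)\sim\tau$, and $p_{k+1}(z_*)$ is of exact order $1/k$.

Theorem 5.1 follows from the next two lemmas. For the upper bound, combine Lemma 5.1 for small $\theta$ with Markov's inequality. In both proofs $T\ge1$ is held fixed while $n\to\infty$, and is made large afterwards.

LEMMA 5.1. *For $0<\theta<1$,*

$$\limsup\tau^{-1}\log E[W_*^\theta]\le(\theta^3-\theta)/24.$$

PROOF. Write $C_\theta$ for constants depending only on $\theta$. Put $Y_\ell(x,y)=p_\ell(y-x)W_\ell(x,y)$. By (4.2), this is the integral of

$$p_1(x_1-x)p_1(x_2-x_1)\cdots p_1(y-x_{\ell-1})$$

with each $x_i$ integrated against $\Pi/\rho$.

Set $\ell=\lfloor2T\rho^2\rfloor$ and $r=\lceil\rho^2\rceil$. Divide the $k+1$ steps of a path into $m$ *long* stretches of $\ell$ steps, each preceded by a *short* stretch of $r$ steps, and a final stretch of between $r$ and $\ell+2r$ steps. Then $m\sim\tau/(T+1/2)$.

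Tile the plane with the boxes $\rho(v+[0,1)^2)$, $v\in\mathbb Z^2$, and put

$$q_j(v)=\rho^2\sup\{p_j(x):x\in\rho(v+[-1,1]^2)\}.$$

The gamma density with shape $j$ is log-concave with mean and variance $j$. It is therefore at most $Cj^{-1/2}\exp(-c|x-j|/j^{1/2})$. Hence

$$q_j(v)\le C\exp\big(-c|\rho v-(j,j)|/j^{1/2}\big),\qquad j\ge\rho^2.\tag{5.1}$$

In particular, $\sum_vq_r(v)^\theta\le C_\theta$.

Let $B$ and $B'$ be boxes, with $B'$ weakly above and to the right of $B$. Let $M(B,B')$ be the smallest rectangle containing them, with $B$ and $B'$ removed. Define

$$V(B,B')=\rho^{-2}\int_B\int_{B'}E[Y_\ell(x,y)\mid\Pi\cap M(B,B')]\,dy\,dx,$$

with $Y_\ell(x,y)=0$ unless $x\prec y$. For other pairs of boxes put $V=0$. The sum $\Lambda=\sum_{B'}E[V(B,B')^\theta]$ does not depend on $B$.

Classify paths by the sequence $I=(B_1,B_1',\dots,B_m,B_m')$ of boxes containing the first and last points of the long stretches. Let $Y_I$ be the corresponding part of $Y_{k+1}(0,z_*)$. Only weakly increasing sequences contribute. For such a sequence put $M_b=M(B_b,B_b')$.

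A point of the $b$th rectangle that precedes a point of $B_b$ lies in $B_b$. One that follows a point of $B_b'$ lies in $B_b'$. Consequently the sets $M_b$ are disjoint, and only interior points of the $b$th long stretch can lie in $M_b$.

By Mecke's formula, conditioning on $\Pi\cap\bigcup_bM_b$ replaces $\Pi/\rho$ by Lebesgue measure outside this union. Each short stretch then contributes a deterministic factor $p_r$. The final stretch contributes at most $C\rho^{-2}$. Thus

$$E\Big[Y_I\,\Big|\,\Pi\cap\bigcup_bM_b\Big]\le C\rho^{-2}\prod_{b=1}^mq_r(v_b)V(B_b,B_b').$$

Here $v_b$ is the difference of the indices of $B_b$ and $B_{b-1}'$, and $B_0'$ is the box containing the origin. The factors $V(B_b,B_b')$ are independent. Use the subadditivity and concavity of $x\mapsto x^\theta$, and sum over $I$, to obtain

$$E[W_*^\theta]\le(Ck/\rho^2)^\theta(C_\theta\Lambda)^m.\tag{5.2}$$

To bound $\Lambda$, let $B$ have index 0 and $B'$ index $v$. Call $v$ *far* if $|\rho v-(\ell,\ell)|>T^2\rho$. Since $E[V(B,B')]\le q_\ell(v)$, Jensen's inequality and (5.1) bound the contribution of the far indices by

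$$C_\theta T\exp(-c\theta T^{3/2})\le C_\theta e^{-\theta T}.$$

There are at most $CT^4$ other indices. Because $p_\ell\le C\rho^{-2}$, each corresponding $V(B,B')$ is at most $C$ times the average over $B\times B'$ of $E[W_\ell(x,y)\mid\Pi\cap M(B,B')]$.

Lemma 4.1 applies to this average along any subsequence on which the bounded integer $v'-v''$ is constant. By shear invariance, the limit has the law of

$$\mathcal V_T=\iint\mathcal W(0,a;T,b)\,\nu(da)\,\nu(db),$$

where $\nu$ is the triangular distribution on $[-1/2,1/2]$. The averages have mean 1, so their $\theta$th moments converge as well. Therefore

$$\limsup\Lambda\le CT^4E[\mathcal V_T^\theta]+C_\theta e^{-\theta T}.\tag{5.3}$$

Finally we compare $\mathcal V_T$ with $\mathcal W_{T+2}$. Restrict the Chapman–Kolmogorov equation to $|a|,|b|\le1/2$. On this set the ratio $\phi_1(a)\phi_T(b-a)\phi_1(b)/\phi_{T+2}(0)$ is bounded below by an absolute constant, and $\nu$ has a bounded density. Hence

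$$\mathcal W(-1,0;T+1,0)\ge c\iint\mathcal W(-1,0;0,a)\,\mathcal W(0,a;T,b)\,\mathcal W(T,b;T+1,0)\,\nu(da)\,\nu(db).$$

Raise both sides to the power $\theta$. Apply Jensen's inequality for the probability measure $\mathcal W(0,a;T,b)\nu(da)\nu(db)/\mathcal V_T$, and use the independence in (F1). This gives

$$E[\mathcal W_{T+2}^\theta]\ge c^\theta E[\mathcal V_T^\theta]\,(E[\mathcal W_1^\theta])^2.$$

Together with (5.2) and (5.3), it follows that

$$\limsup\tau^{-1}\log E[W_*^\theta]\le\frac{\log\big(C_\theta T^4E[\mathcal W_{T+2}^\theta]+C_\theta e^{-\theta T}\big)}{T+1/2}.$$

Let $T\to\infty$ and apply (F3). $\square$

LEMMA 5.2. *For $0<\gamma<1/4$,*

$$P\big(\log W_*\ge-(1/24+3\gamma)\tau\big)\to1.$$

PROOF. Choose an even integer $m\sim\tau/T$. Write $k=\ell_1+\dots+\ell_m$ with each $\ell_b$ equal to $\lfloor k/m\rfloor$ or $\lfloor k/m\rfloor+1$. Then $\ell_b\sim2T\rho^2$. Put $K_b=\ell_1+\dots+\ell_b$ and $s=\lceil\gamma T\rho\rceil$.

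Consider the sites $(b,i)$ with $0\le b\le m$, $|i|\le\min(b,m-b)$ and $b+i$ even. Join $(b-1,i)$ to $(b,i\pm1)$ by oriented edges. Attach to $(b,i)$ the anchor $(K_b+is,K_b-is)$ and the set of lattice points

$$B(b,i)=(K_b+is,K_b-is)+\{1,\dots,\lceil\rho\rceil\}^2.$$

For the two end sites use instead $B(0,0)=\{(0,0)\}$ and $B(m,0)=\{(k,k)\}$.

Let $z$ and $y$ belong to the sets at the two ends of an edge from level $b-1$ to level $b$. Put $y^-=y-(1,1)$. A *link* from $z$ to $y$ is a chain of $\ell_b$ points of $\Pi$ with the following properties. The first $\ell_b-1$ points lie between $z$ and $y^-$, within maximum-norm distance $3T\rho$ of the segment joining these two points. The last point lies between $y^-$ and $y$.

Put $\delta=e^{-(1/24+\gamma)T}$. Call $(z,y)$ *good* if the number of links is at least $\delta\rho E[N_{\ell_b}(z,y^-)]$. We bound the probability that a pair is not good using three observations.

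1. By Lemma 4.1, $W_{\ell_b}(z,y^-)$ converges in distribution to $\mathcal W_T$ along every sequence of such pairs.
2. By the Dvoretzky–Kiefer–Wolfowitz inequality [Massart (1990)], the uniform chain violates the distance constraint with probability at most $4e^{-T}$ for large $n$. By Markov's inequality, the chains that violate it number more than $\delta E[N_{\ell_b}(z,y^-)]$ with probability at most $4e^{-T}/\delta\le4e^{-T/2}$.
3. The unit square between $y^-$ and $y$ contains at least $\rho/2$ points with probability tending to 1.

Thus, for large $n$, every pair fails to be good with probability at most

$$\eta(T)=P(\mathcal W_T\le3\delta)+5e^{-T/2}.$$

By (F2), $\eta(T)\to0$ as $T\to\infty$.

The coordinates of $y^--z$ differ from $\ell_b$ by at most $(\gamma T+1)\rho+O(1)$. The local central limit theorem gives $p_{\ell_b}(y^--z)\ge cT^{-1}\rho^{-2}e^{-\gamma^2T}$. By (4.2), a good pair therefore has at least

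$$\alpha\rho^{\ell_b-2}e^{|y-z|_1}\quad\text{links},\qquad\alpha=cT^{-1}e^{-(1/24+\gamma+\gamma^2)T}.\tag{5.4}$$

Declare an edge *open* if at least $7/8$ of its pairs are good. By Markov's inequality it is closed with probability at most $8\eta(T)$. Its state depends only on the points of $\Pi$ within maximum-norm distance $6T\rho$ of the segment joining its anchors. For large $n$, this region meets the regions of at most $D=C/\gamma$ other edges. Note that $D$ does not depend on $T$.

The sites form a square portion of a rotated square lattice, with opposite corners $(0,0)$ and $(m,0)$. Suppose that no open oriented path joins these corners. Then the boundary of the set reachable from $(0,0)$ contains a self-avoiding dual path that runs from the boundary part with $i>0$ to the part with $i<0$. Each of its steps in the direction of decreasing $i$ crosses a closed edge, and these are at least half of its steps.

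A dual path of this kind with $L$ steps has at most $2L$ possible starting points, so there are at most $2L3^L$ such paths. Among the edges that must be closed, at least $L/(2D+2)$ have disjoint regions. Hence, for large $T$, the probability that no open path exists is at most

$$\sum_{L\ge1}2L3^L(8\eta(T))^{L/(2D+2)}.\tag{5.5}$$

This bound is free of $m$ and tends to 0 as $T\to\infty$.

Suppose now that an open path exists, and let $B_0,\dots,B_m$ be the sets along it. Concatenations of links are chains. Different concatenations give different chains, because the $K_b$th point determines the lattice point used in $B_b$. We claim that, for $1\le b\le m$, at least half of the points $y\in B_b$ are reached from the origin by at least

$$(\alpha/4)^b\rho^{K_b-2}e^{|y|_1}\tag{5.6}$$

concatenations.

For $b=1$ this follows from (5.4). Assume it for $b-1$. Since the next edge is open, at least half of the points $y\in B_b$ form good pairs with at least $3/4$ of $B_{b-1}$. Each such $y$ forms a good pair with at least $|B_{b-1}|/4\ge\rho^2/4$ points for which the claim holds. Multiplying (5.6) for $b-1$ by (5.4) and summing over these points proves the claim for $b$.

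For $b=m$ we obtain $N_{k+1}(0,z_*)\ge(\alpha/4)^m\rho^{k-2}e^{2k}$. By (4.2), the mean of this count is at most $C\rho^ke^{2k}/k$. Since $k\ge\rho^2$ eventually, $W_*\ge c(\alpha/4)^m$. For large $T$ we have $\log(\alpha/4)\ge-(1/24+2\gamma)T$, and $mT\sim\tau$. So the upper limit of the probability that the asserted inequality fails is at most (5.5). Let $T\to\infty$. $\square$

REMARK 5.1. Theorem 5.1 gives only the leading order of $\log W$. Fact (F2) suggests Tracy–Widom fluctuations of order $\tau^{1/3}$ in this range. We have not proved this. Nor do we determine the leading order for $k$ proportional to $n^{1/2}$, or the limit laws at the thresholds for $d\ge3$.

**6. Detecting a planted subsequence.** The results have a direct statistical meaning. Start from a uniform permutation, choose $k$ positions at random, and rearrange the entries in these positions in increasing order. The resulting law has density $W_{n,k}$ with respect to the uniform law. For testing one law against the other, the smallest sum of the two error probabilities is therefore

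$$R_{n,k}=E[\min(W_{n,k},1)].$$

By Theorems 3.1, 4.1 and 5.1,

$$R_{n,k}\to\begin{cases}1,&\tau\to0,\\ E[\min(\mathcal W_T,1)],&\tau\to T\in(0,\infty),\\ 0,&\tau\to\infty.\end{cases}$$

The middle value lies strictly between 0 and 1, because $\mathcal W_T$ is positive and nondegenerate with mean 1. Consistent detection is thus possible if and only if $k/n^{2/5}\to\infty$. In particular, a planted subsequence can be detected even when it is shorter, by a power of $n$, than the longest increasing subsequence that occurs by chance.
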